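\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cL{{\cal L}}
\def\cM{{\cal M}}
\def\cX{{\cal X}}
\def\one{{\bf 1}}

\begin{document}

\title{\bf Multicommodity flow without the quadratic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Integer flow of any number of commodities over a digraph with $t$ edges can be
optimized in time $t^{O(t^2)}$ times a polynomial. We lower this factor to
$(tU)^{O(t)}$ for convex costs and commodities of size at most $U$, and to
$t^{O(t)}$ for commodities of any size with linear costs and a single source
or a single sink. Both bounds come from a deterministic algorithm for
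multiple-choice $n$-fold integer programs whose exponent is linear in the number
of linking constraints. The same algorithm disproves the ILP Hypothesis of
Rohwedder and W\k{e}grzycki.
\end{abstract}

\section{Introduction}

In the {\em many-commodity transshipment problem}, $l$ kinds of indivisible goods
share a digraph $G$ with $s$ vertices, none of them isolated, and $t$ edges.
Commodity $k$ has a demand vector $d^k\in\Z^s$. A vertex $v$ is a {\em source} of
the commodity if $d^k_v>0$, a {\em sink} if $d^k_v<0$, and a {\em terminal} in
either case. A {\em flow} for a demand vector $d$ is a vector in $\Z_+^t$ whose
outflow minus inflow at every vertex $v$ equals $d_v$. Given capacities $u_e$ and
cost functions $f_e,g^k_e:\Z\to\Z$, the problem is
\begin{equation}\label{flow}
\min\left\{\sum_{e}\Big(f_e\Big(\sum_{k}x^k_e\Big)+\sum_{k}g^k_e(x^k_e)\Big)\ :\
x^k\mbox{ is a flow for }d^k\,,\ \ \sum_{k}x^k\leq u\right\}\ .
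\end{equation}
We call the $f_e$ {\em congestion costs} and the $g^k_e$ {\em commodity costs}.
Numbers are written in binary, and costs are given by evaluation oracles.

Even feasibility is NP-complete over the digraphs $K_{3,n}$ \cite{DO,HOW}.
Hemmecke, Onn and Weismantel \cite{HOW} proved that for convex costs and fixed
$G$ the problem takes polynomial time, with a degree governed by the Graver
complexity of $G$. Parameterized algorithms for $n$-fold integer programming
\cite{HOR,EHK,KLO,HKLV} later made the degree independent of $G$. Since the Graver
basis of an incidence matrix consists of cycles, they give a running time of
$t^{O(t^2)}$ times a polynomial. To our knowledge this is the best bound with an
absolute degree, even if the costs are linear and each commodity is a single unit.
An exponent linear in $t$ was available only with the number of commodities in the
base, as in the factor $(lt)^{O(t)}$ that \cite{JOS} gives for commodities with
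linear costs, one source and one sink.

We remove the square from the exponent in two situations. Throughout, all
algorithms are deterministic and all polynomials have absolute degree.
Section~\ref{Flows} contains the precise statements.

\vskip.2cm
In the first situation the costs are convex and no single commodity is huge.

\begin{theorem}\label{Convex}
The convex many-commodity transshipment problem, with at most $U$ units of each
commodity on each edge, can be solved in time $(tU)^{O(t)}$ times a polynomial.
\end{theorem}

If the costs are nondecreasing, then $U$ can be taken to be the largest total
supply of one commodity. The number of commodities and the capacities are
unrestricted. The factor is $t^{O(t)}$ when $U$ is polynomial in $t$, and it
improves on $t^{O(t^2)}$ whenever $\log U=o(t\log t)$.

\vskip.2cm
In the second situation the demands are arbitrary and the commodity costs are
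linear. Let $\tau$ be the largest number of terminals of a commodity that has at
least two sources and at least two sinks, and let $\tau:=1$ if there is no such
commodity.

\begin{theorem}\label{Linear}
The many-commodity transshipment problem with linear commodity costs and convex
congestion costs can be solved in time $(t\tau^\tau)^{O(t)}$ times a polynomial.
In particular, the factor is $t^{O(t)}$ if every commodity has a single source or
a single sink.
\end{theorem}

For digraphs without parallel edges the earlier factor, in terms of the number of
vertices, was $s^{O(s^4)}$. Since $\tau\leq s$ and $t\leq s^2$, we get the following.

\begin{corollary}
Over $s$-vertex digraphs without parallel edges, the factor is $(sU)^{O(s^2)}$ in
Theorem~\ref{Convex}, and $s^{O(s^3)}$ in Theorem~\ref{Linear} for all demand vectors.
\end{corollary}

The method also applies to the multicommodity transportation problem of
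\cite{HOW}, where $m$ suppliers serve $n$ consumers and each commodity has a volume
per unit.

\begin{theorem}\label{Transportation}
If each consumer takes at most $U$ units of each commodity, then the multicommodity
transportation problem, with arbitrary volumes and costs, can be solved in time
$(mlU)^{O(ml)}$ times a polynomial.
\end{theorem}

The quadratic exponent is not peculiar to flows. For integer programs with $r$
equations, coefficients bounded by $\Delta$, and bounded variables, Eisenbrand and
Weismantel \cite{EW} obtained the factor $(r\Delta)^{O(r^2)}$. The {\em ILP Hypothesis}
of Rohwedder and W\k{e}grzycki \cite{RW} asserts that for constant $\Delta$ no factor
$2^{O(r^{2-\varepsilon})}$ is possible. Our main tool, Theorem~\ref{Choice}, achieves
$(r\Delta)^{O(r)}$ for a wider class of programs, so the hypothesis is false.
We do not reach $t^{O(t)}$ for problem (\ref{flow}) with convex commodity costs and
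arbitrary demands together.

Section~\ref{NFold} develops the integer programming algorithm,
Section~\ref{Flows} derives the three flow theorems from it, and
Section~\ref{Discussion} discusses their limits.

\section{Multiple-choice $n$-fold integer programming}\label{NFold}

\subsection{Background}

Let $S_1,\dots,S_n\subseteq\{-\Delta,\dots,\Delta\}^r$ be nonempty sets with costs
$c_i:S_i\to\Z$, where $\Delta\geq1$, and let $b\in\Z^r$. The {\em multiple-choice
program} is
\begin{equation}\label{choice}
\min\left\{\sum_{i=1}^n c_i(x_i)\ :\ x_i\in S_i\,,\ \sum_{i=1}^n x_i=b\right\}\ .
\end{equation}
It is an $n$-fold integer program \cite{DHOW} with $r$ linking constraints, in which
the admissible values of each brick are listed. It can be solved with a factor
$(r\Delta)^{O(r^2)}$ by \cite{KKM}, or with a factor $(n\Delta)^{O(r)}$ by dynamic
programming. Jansen, Ohnesorge and Schumacher \cite{JOS} obtain $(nr\Delta)^{O(r)}$
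even when the bricks have binary multiplicities.

The closest earlier work is that of Chen, Mao and Zhang \cite{CMZ1,CMZ2,CMZ3}; see
also Jin and Mao \cite{JM} for subset sum. For every {\em fixed} $r$, they solve
linear integer programs with bounded variables in about $\Delta^{2r}$ steps, and
slightly faster in \cite{CMZ3}. Their exponent of $\Delta$ is far smaller than ours.
But their stated bounds hide an unspecified function of $r$, and for flows of small
commodities that function is the whole issue. Their proofs use generalized
arithmetic progressions and convex geometry, and ours uses neither.

\vskip.2cm
A {\em selection} is a tuple $x$ with $x_i\in S_i$ for all $i\in[n]:=\{1,\dots,n\}$.
For $I\subseteq[n]$ put $\sigma_I(x):=\sum_{i\in I}x_i$ and
$c_I(x):=\sum_{i\in I}c_i(x_i)$. We omit the subscript when $I=[n]$. The
{\em distance} between two selections is the number of indices at which they
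differ, and $\|\cdot\|$ is the maximum norm.

Number the elements of each $S_i$ from $0$, let $M:=\max_i|S_i|$, and replace
$c_i(v)$ by $M^nc_i(v)+M^{i-1}\cdot(\mbox{number of }v)$. This only breaks ties, so
a feasible program now has a unique optimum $x^*$. Statements about $x^*$ below
assume feasibility, while the size and time bounds hold regardless. Uniqueness gives
\begin{equation}\label{heredity}
\sigma_I(y)=\sigma_I(x^*)\ \mbox{ and }\ c_I(y)\leq c_I(x^*)
\quad\Longrightarrow\quad y\mbox{ agrees with }x^*\mbox{ on }I\ .
\end{equation}

Let $\lambda$ be the least integer with $\lambda\geq100$ and
$2^\lambda\geq(n\lambda^{60}\Delta)^{10r}$, and put
$$L\ :=\ (\lambda^{60}\Delta)^r\ .$$
Then $r\leq\lambda$, $\log_2n\leq\lambda$, $(nL)^{10}\leq2^\lambda$ and
$(4n\Delta+1)^r\leq2^\lambda$. Also $\lambda=O(r\log(2rn\Delta))$, so the inequality
$(1+\ln n)^k\leq k!\,en$ with $k=60r$ gives
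\begin{equation}\label{Lbound}
L\ \leq\ (2r\Delta)^{O(r)}\,n\ .
\end{equation}
We call a computation {\em efficient} if it takes time polynomial in $n$, $L$ and the
encoding length of the input. No attempt is made to optimize the powers of $\lambda$.

The algorithm keeps a list of selections, one of which is close to $x^*$, and
alternates two steps. {\em Refinement} divides the distance to $x^*$ by
$\lambda^{46}$ and multiplies the length of the list by at most $L$. {\em Pruning}
cuts the length back to $nL$ and multiplies the distance by at most $\lambda^{45}$.
Both steps use the following standard form of the method of conditional
expectations \cite{Rag}. We write $\phi(I):=\sum_{i\in I}\phi_i$.

\begin{lemma}\label{Partition}
Given a set $\Phi$ of rational vectors in $[-1,1]^n$, a rational $0<\delta\leq1$, and
a positive integer $p$ with $2p|\Phi|\leq2^\lambda$, one can find, in time polynomial
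in $p$ and the encoding length, a partition of $[n]$ into $p$ possibly empty parts
such that every part $I$ and every $\phi\in\Phi$ satisfy
$$\left|\phi(I)-\frac{\phi([n])}{p}\right|\ \leq\
\frac{\delta\|\phi\|_1}{p}+\frac{\lambda}{\delta}\ .$$
\end{lemma}

\begin{proof}
For $\phi\in\Phi\cup-\Phi$ put $\xi_i:=\delta\phi_i+\delta^2\phi_i^2$, so that
$e^{\delta\phi_i}\leq1+\xi_i$. If the indices are sent to parts independently and
uniformly, then for each part $I$ the positive variable
$\prod_{i\in I}(1+\xi_i)/\prod_{i=1}^n(1+\xi_i/p)$ has expectation $1$. Place the
indices one by one without increasing the conditional expectation of the sum of
these variables. In the end each variable is at most $2^\lambda$. Taking logarithms,
$\delta\phi(I)\leq\lambda+\sum_i\xi_i/p$, and the claim follows.
\end{proof}

\subsection{Refinement}

The idea is to track $x^*$ exactly on a sparse sample of the indices and only
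approximately elsewhere. The sample is built by repeated halving, as in the
merge-and-reduce method \cite{Mat}. A related halving technique, due to Chan, is used
in \cite{CMZ3}.

\begin{lemma}\label{Refine}
Given a selection $z$ and an integer $1\leq D\leq n$, one can efficiently compute at
most $L$ selections such that, if $z$ is within distance $D$ of $x^*$, then one of them
is within distance $D/\lambda^{46}$ of $x^*$.
\end{lemma}

\begin{proof}
Put $K:=\lambda^{51}$, and call an index at which a selection differs from $z$ a
{\em change}. Let $j^*\leq\lambda$ be the least nonnegative integer with
$2^{j^*}K\geq D$. For $j=0,\dots,j^*$ we construct a set $I_j\subseteq[n]$ and, for
every interval $J\subseteq[n]$, a list $\cL_j(J)$ of at most $L$ selections on $J$.
Empty intervals are allowed.

Let $I_0:=[n]$. For each possible value of $\sigma_J$, put in $\cL_0(J)$ a cheapest
selection on $J$ with that sum and at most $K$ changes. There are at most
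$(4K\Delta+1)^r\leq L$ such sums, and dynamic programming finds the list efficiently.

For $j\geq1$, let $\cM_j(J)$ consist of all concatenations of a member of
$\cL_{j-1}(J')$ and a member of $\cL_{j-1}(J'')$, over all ways of cutting $J$ into two
intervals $J',J''$. Each of these has at most $2^jK$ changes. Consider any two
selections $y,y'$, each equal to $z$ or belonging to some list $\cM_j(\cdot)$, and any
interval on which both are defined. Form the indicator vector of the indices of
$I_{j-1}$ in that interval at which $y$ and $y'$ differ. There are at most $9n^8L^4$
such vectors. Apply Lemma~\ref{Partition} to them on the ground set $I_{j-1}$, with
$p=2$ and $\delta=1/(2\lambda)$, and let $I_j$ be one of the two parts. Each of the
vectors then satisfies
\begin{equation}\label{halving}
|2\phi(I_j)-\phi(I_{j-1})|\ \leq\ \phi(I_{j-1})/(2\lambda)+4\lambda^2\ .
\end{equation}
Finally, for each value of $\sigma_{J\cap I_j}$ attained in $\cM_j(J)$, put in
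$\cL_j(J)$ one member with this value that minimizes $c_{J\cap I_j}$.

Let each of $y,y'$ be $z$ or a member of $\cM_j(J)$, and let $a_i$ be $2^i$ times the
number of indices in $J\cap I_i$ at which they differ. For $1\leq i\leq j$, a member of
$\cM_j(J)$ is a concatenation of $2^{j-i}$ members of lists $\cM_i(\cdot)$. So $J$ splits
into at most $2^{j-i+1}$ intervals to which (\ref{halving}) applies at level $i$.
Summing over them gives$$|a_i-a_{i-1}|\ \leq\ a_{i-1}/(2\lambda)+2^{j+2}\lambda^2\ .$$
Since $j\leq\lambda$, iterating this yields
\begin{equation}\label{faithful}
a_j\leq2a_0+2^{j+3}\lambda^3\qquad\mbox{and}\qquad a_0\leq2a_j+2^{j+3}\lambda^3\ .
\end{equation}
The first inequality with $y'=z$ shows that a member of $\cM_j(J)$ has at most
$2K+8\lambda^3\leq3K$ changes in $I_j$. Hence $|\cL_j(J)|\leq(12K\Delta+1)^r\leq L$, and
the construction is efficient.

We claim that if $x^*$ has at most $2^jK$ changes in $J$, then some member of $\cL_j(J)$
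agrees with $x^*$ on $J\cap I_j$ and differs from it at no more than
$j2^{j+3}\lambda^3$ indices of $J$. For $j=0$ this follows from (\ref{heredity}). For
$j\geq1$, cut $J$ into two intervals with at most $2^{j-1}K$ changes each. By induction
some $y\in\cM_j(J)$ agrees with $x^*$ on $J\cap I_{j-1}\supseteq J\cap I_j$ and differs
from it at no more than $(j-1)2^{j+3}\lambda^3$ indices. Let $y'\in\cL_j(J)$ be the
member kept for the sum $\sigma_{J\cap I_j}(y)$. By (\ref{heredity}), $y'$ also agrees
with $x^*$ on $J\cap I_j$. So $a_j=0$ for the pair $y,y'$, and by (\ref{faithful}) they
differ at no more than $2^{j+3}\lambda^3$ indices. This proves the claim.

Output $\cL_{j^*}([n])$. If $j^*=0$ the distance in the claim is zero. Otherwise
$2^{j^*}<2D/K$, and the distance is at most $16\lambda^4D/K\leq D/\lambda^{46}$.
\end{proof}

\subsection{Pruning}

Pruning is based on a fractional relaxation of an improving step. Put
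$\mu:=\lambda^{10}$.

\begin{definition}
An {\em exchange} for a selection $x$ in a set $I\subseteq[n]$ is a sequence of
selections $y^1,\dots,y^\mu$ that agree with $x$ outside $I$, are not all equal to $x$,
and satisfy
$$\sum_{j=1}^\mu\sigma(y^j)=\mu\,\sigma(x)\qquad\mbox{and}\qquad
\sum_{j=1}^\mu c(y^j)\leq\mu\,c(x)\ .$$
\end{definition}

Whether $x$ has an exchange in $I$ depends only on the restriction of $x$ to $I$.
The optimum may have exchanges, but not many disjoint ones. To prove this we obtain
disjoint sets with equal sums from the sunflower lemma, a device of Erd\H{o}s and
S\'ark\"ozy \cite{ES}. The sunflower lemma \cite{ER} says that among more than
$k!(\mu-1)^k$ distinct $k$-element sets there are $\mu$ whose pairwise intersections
all coincide.

\begin{lemma}\label{Few}
The optimum $x^*$ does not have exchanges in $\lambda^{33}$ pairwise disjoint sets.
\end{lemma}

\begin{proof}
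Suppose that $(y^{q,j})_{j\in\Z/\mu\Z}$, for $q=1,\dots,T:=\lambda^{33}$, are exchanges
for $x^*$ in disjoint sets $I_q$. Let $v^q\in\Z^{r\mu}$ have the blocks
$v^q_j:=\sigma(y^{q,j})-\sigma(x^*)$, so that $\sum_jv^q_j=0$. By disjointness, every
subset sum of the $v^q$ has norm at most $2n\Delta$. So there are at most
$(4n\Delta+1)^{r\mu}\leq2^k$ different subset sums, where $k:=\lambda\mu$.

Since $T\geq2\mu k^2$, the set $[T]$ has at least $(2\mu k)^k$ subsets of size $k$, and
at least $(\mu k)^k>k!(\mu-1)^k$ of them have the same sum. Apply the sunflower lemma
and delete the common intersection. This leaves disjoint nonempty sets
$P_a\subseteq[T]$, for $a\in\Z/\mu\Z$, on which the $v^q$ have one and the same sum $v$.

For $j\in\Z/\mu\Z$, let $w^j$ agree with $y^{q,j+a}$ on $I_q$ whenever $q\in P_a$, and
with $x^*$ elsewhere. Then $\sigma(w^j)-\sigma(x^*)=\sum_av_{j+a}=0$, so every $w^j$ is
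feasible. As $j$ varies, each member of each chosen exchange is used exactly once.
Hence $\sum_jc(w^j)\leq\mu\,c(x^*)$, and the $w^j$ are not all equal to $x^*$. This
contradicts the uniqueness of the optimum.
\end{proof}

It remains to find exchanges. We first attach a short integer vector to each pair of
selections in the list. Put
$$Q:=\lambda^8\,,\qquad B:=\lambda^{22}\Delta\,,\qquad N:=2(2\lambda B+1)^r+1\ .$$
The basis used in the next proof is the approximate barycentric spanner of Awerbuch
and Kleinberg \cite{AK}.

\begin{lemma}\label{Labels}
Let $1\leq R\leq n$ be an integer, let $p:=R+\lambda^{33}$, and let $\cX$ be a set of at
most $nL^2$ selections with $\|\sigma(x)-b\|\leq2R\Delta$. One can efficiently find a
partition of $[n]$ into $p$ parts such that, for every part $I$ and all $x,y\in\cX$:
\begin{enumerate}
\item[\rm(a)] if $x$ and $y$ agree on $I$ then their distance is at most $2p\lambda^{11}$;
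\item[\rm(b)] there is an efficiently computable $\rho^{xy}=\rho^{yx}\in\{0,\pm1\}^I$
for which the vector
$$h(x,y)\ :=\ \sum_{i\in I}(Q-\rho^{xy}_i)(y_i-x_i)$$
has norm at most $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a pair $x,y$, and put $a_i:=y_i-x_i$ and $H:=2p\lambda^{21}\Delta$. Consider the
zonotope
$$Z\ :=\ \Big\{\sum_{i=1}^n\beta_ia_i+H\omega\ :\ \beta\in[-1,1]^n,\
\omega\in[-1,1]^r\Big\}\ .$$
Start with the matrix $V$ equal to $H$ times the identity. As long as some $v\in Z$ has
$|(V^{-1}v)_k|>2$ for some $k$, replace column $k$ of $V$ by such a $v$, found by
choosing $\beta$ and $\omega$ to be suitable sign vectors. Each replacement more than
doubles $|\det V|$, so the process is efficient. It ends with columns
$v^j=\sum_i\beta^j_ia_i+H\omega^j$ such that $\|V^{-1}v\|\leq2$ on $Z$. In particular
$\sum_i|(V^{-1}a_i)_k|\leq2$ for each $k$. Also $\|V^{-1}a_i\|\leq2/(p\lambda^{21})$,
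because $p\lambda^{21}a_i\in Z$.

Let $\beta^0$ be the all-ones vector. For $0\leq j\leq r$ and $1\leq k\leq r$, put in
$\Phi$ the vector with entries $\frac12p\lambda^{21}\beta^j_i(V^{-1}a_i)_k$. It lies in
$[-1,1]^n$ and has $\ell_1$-norm at most $p\lambda^{21}$. Also put in $\Phi$ the
indicator vector of $\{i:x_i\neq y_i\}$. Do this for all pairs. Then
$2p|\Phi|\leq(nL)^{10}$, and we apply Lemma~\ref{Partition} with $\delta=\lambda^{-10}$.
The indicator vectors give (a). The other vectors give, for each pair and each part $I$,
$$\|V^{-1}\varepsilon^j\|\leq4\lambda^{-10}\,,\qquad\mbox{where}\qquad
\varepsilon^j:=p\sum_{i\in I}\beta^j_ia_i-\sum_{i=1}^n\beta^j_ia_i\quad(0\leq j\leq r)\ .$$

Let $\tilde V$ have the columns
$v^j+\varepsilon^j=p\sum_{i\in I}\beta^j_ia_i+H\omega^j$ for $1\leq j\leq r$. Each entry
of $V^{-1}\tilde V$ is within $4\lambda^{-10}\leq1/(2r)$ of the corresponding entry of
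the identity matrix. So $\tilde V\gamma=\varepsilon^0$ has a solution with
$\|\gamma\|\leq8\lambda^{-10}$, and hence $\|\gamma\|_1\leq1/Q$. Put
$\rho_i:=Q\sum_{j=1}^r\gamma_j\beta^j_i\in[-1,1]$. Multiplying
$\tilde V\gamma=\varepsilon^0$ by $Q$ and rearranging,
$$p\sum_{i\in I}(Q-\rho_i)a_i\ =\
Q\big(\sigma(y)-\sigma(x)\big)+HQ\sum_{j=1}^r\gamma_j\omega^j\ .$$
The right side has norm at most $4QR\Delta+H$. Therefore
$\|\sum_{i\in I}(Q-\rho_i)a_i\|\leq4Q\Delta+2\lambda^{21}\Delta$.

Replace $\rho$ by a vertex of the polytope of all vectors in $[-1,1]^I$ with the same
value of $\sum_{i\in I}\rho_ia_i$. At most $r$ of its entries differ from $\pm1$. Setting
these to zero changes the sum by at most $2r\Delta$, which proves (b).
\end{proof}

Given a function $h$ with $h(x,y)=-h(y,x)$, a {\em walk} in a set $Y$ is any finite
sequence of elements of $Y$, and its {\em label} is the sum of $h$ over its steps. A walk
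is {\em null} if its label is zero. The next lemma is the heart of the argument. Its
point is that the null walks stay inside the small set that they connect. The proof uses
the familiar ball-growing decomposition \cite{Awe}.

\begin{lemma}\label{Walks}
Let $|X|=N$, and let $h:X\times X\to\Z^r$ satisfy $h(x,y)=-h(y,x)$ and $\|h(x,y)\|\leq B$.
One can efficiently find a set $Y\subseteq X$ with $2\leq|Y|\leq2\lambda$, an element
$x^0\in Y$, and, for each $x\in Y$, a null walk in $Y$ from $x^0$ to $x$ with at most
$\lambda^6$ steps.
\end{lemma}

\begin{proof}
Call a sequence of vectors {\em dissociated} if no nontrivial combination of its terms
with coefficients $0,\pm1$ vanishes. The subset sums of such a sequence are distinct.
Since $(6\lambda B+1)^r<2^\lambda$, a dissociated sequence of integer vectors of norm at
most $3B$ has fewer than $\lambda$ terms.

For $Y\subseteq X$ and $x,y\in Y$, let $\nu_Y(x,y)$ be the least number of steps of a
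null walk in $Y$ from $x$ to $y$, possibly infinite. This function is symmetric and
obeys the triangle inequality. For $k\leq\lambda^6$, breadth-first search on
$Y\times\{-kB,\dots,kB\}^r$ efficiently decides whether $\nu_Y(x,y)\leq k$. Call $Y$
{\em tight} if $|Y|\geq2$ and $\nu_Y\leq8\lambda^4$ on all its pairs. We first find a
tight set, of any size.

To {\em split} a set $Y$, join $x,y\in Y$ by an edge when $\nu_Y(x,y)\leq2\lambda$. Grow
a ball around a vertex of this graph until the next layer has at most $1/(2\lambda)$
times as many vertices as the ball. Declare the ball a {\em child} of $Y$, discard that
layer, and repeat in the graph that remains. Every radius is at most $2\lambda^2$,
because $(1+1/(2\lambda))^{2\lambda^2}\geq2^\lambda\geq N$. Thus:
\begin{enumerate}
\item[(i)] $\nu_Y>2\lambda$ between different children;
\item[(ii)] $\nu_Y\leq8\lambda^3$ within each child;
\item[(iii)] at most $|Y|/(2\lambda)$ elements are discarded.
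\end{enumerate}
Split $X$, and recursively split every child with at least two elements. Stop as soon as
a child is tight. Suppose that this never happens.

Consider a chain $X=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_k$ of successive children
with $|Y_k|\geq2$ and $k\leq\lambda$. For each $j\geq1$ choose $x^j,y^j\in Y_j$ with
$\nu_{Y_j}(x^j,y^j)>8\lambda^4$, and put $u_j:=h(x^j,y^j)$. By (ii), $u_j$ is the label
of a closed walk in $Y_{j-1}$ with at most $8\lambda^3+1$ steps. We claim that
$u_1,\dots,u_k$ is dissociated. If not, then $u_j+\sum_{i>j}\epsilon_iu_i=0$ for some
$j$ and some $\epsilon_i\in\{0,\pm1\}$. Step from $x^j$ to $y^j$. Then, for each $i>j$
with $\epsilon_i\neq0$, step to the closed walk for $u_i$, traverse it in the direction
given by $\epsilon_i$, and step back to $y^j$. The two connecting steps cancel. The
result is a null walk in $Y_j$ from $x^j$ to $y^j$ with at most
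$1+(\lambda-1)(8\lambda^3+3)\leq8\lambda^4$ steps, a contradiction. So the sequence is
dissociated and $k<\lambda$.

The recursion therefore has depth at most $\lambda$. By (iii), at least $N/2$ elements
of $X$ end up as singleton children. Choose one element from every set in the recursion
tree. For each singleton $\{x\}$, walk through the chosen elements of its ancestors,
from the root down to $x$. This walk has at most $\lambda$ steps, so its label has norm
at most $\lambda B$. As $N/2>(2\lambda B+1)^r$, two singletons $\{x\}$ and $\{y\}$ get the
same label. Let $Y$ be their last common ancestor. Deleting the common beginning of the
two walks leaves a null walk in $Y$ from $x$ to $y$ with at most $2\lambda$ steps. This
contradicts (i). So the procedure efficiently finds a tight set $Y'$.

To shrink $Y'$, fix distinct $x^0,x^1\in Y'$. For $y,y'\in Y'$ put
$$\theta(y,y')\ :=\ h(x^0,y)+h(y,y')+h(y',x^0)\ .$$
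Greedily choose a maximal dissociated sequence $\Theta$ of these vectors. It has fewer
than $\lambda$ terms, and every $\theta(y,y')$ is a combination of them with coefficients
$0,\pm1$. Let $Y$ consist of $x^0$, $x^1$, and one pair $y,y'$ for each term of $\Theta$.
Then $2\leq|Y|\leq2\lambda$, and every $\theta(y,y')$ is the label of a closed walk in $Y$
at $x^0$ with at most $3(\lambda-1)$ steps. Given $x\in Y$, take a null walk
$x^0=y^0,y^1,\dots,y^k=x$ in $Y'$ with $k\leq8\lambda^4$. By telescoping,
$$\sum_{j=1}^k\theta(y^{j-1},y^j)+h(x^0,x)\ =\ 0\ .$$
This gives a null walk in $Y$ from $x^0$ to $x$ with at most $24\lambda^5\leq\lambda^6$
steps.
\end{proof}

Null walks give an exchange, in which each member of $Y$ moves toward the others.

\begin{lemma}\label{Exchange}
Let $I$ be a part in Lemma~\ref{Labels}. Given $N$ members of $\cX$ with distinct
restrictions to $I$, one can efficiently find one of them that has an exchange in $I$.
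\end{lemma}

\begin{proof}
Apply Lemma~\ref{Walks} to these members and the function $h$ of Lemma~\ref{Labels}.
We work with integer vectors indexed by the pairs $(i,v)$ with $i\in I$ and $v\in S_i$.
Let $e_{i,v}$ be the unit vectors, and define linear maps by $\sigma(e_{i,v}):=v$ and
$c(e_{i,v}):=c_i(v)$. For a selection $x$ put $\bar x:=\sum_{i\in I}e_{i,x_i}$.

For $x\in Y$, let $\eta^x$ be the sum of
$\sum_{i\in I}\rho^{yy'}_i(e_{i,y'_i}-e_{i,y_i})$ over the steps $(y,y')$ of the null walk
from $x^0$ to $x$. Then $\|\eta^x\|\leq\lambda^6$. The label of this walk is
$\sigma(Q\bar x-Q\bar x^0-\eta^x)$, so the vectors $w^x:=Q\bar x-\eta^x$ all have the same
image under $\sigma$. Define
$$\kappa^x\ :=\ \sum_{y\in Y}(w^y-w^x)\ =\
Q\sum_{y\in Y}(\bar y-\bar x)-\sum_{y\in Y}(\eta^y-\eta^x)\ .$$
Then $\sigma(\kappa^x)=0$. Also $\sum_{x\in Y}\kappa^x=0$, so we can choose $x\in Y$ with
$c(\kappa^x)\leq0$.

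For each $i\in I$ the entries $\kappa^x_{i,v}$ sum to zero. Since the walks stay in $Y$,
the entry $\kappa^x_{i,v}$ vanishes unless $v=y_i$ for some $y\in Y$. The sum involving
$\eta$ has norm at most $4\lambda^7<Q$. Hence $\kappa^x_{i,v}>0$ whenever $v=y_i\neq x_i$
for some $y\in Y$, and $\kappa^x_{i,x_i}\geq-2\lambda Q-4\lambda^7\geq-\mu$.

So $\mu\bar x+\kappa^x$ is a nonnegative integer vector whose entries sum to $\mu$ for
each $i\in I$. It therefore equals $\bar y^1+\dots+\bar y^\mu$ for some selections $y^j$
that agree with $x$ outside $I$. The members of $Y$ differ on $I$, so $\kappa^x\neq0$, and
the $y^j$ form an exchange for $x$.
\end{proof}

\begin{lemma}\label{Prune}
Given a list of at most $nL^2$ selections and an integer $1\leq R\leq n$, one can
efficiently compute a sublist of length at most $nL$ such that, if the list has a member
within distance $R$ of $x^*$, then the sublist has a member within distance
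$\lambda^{45}R$ of $x^*$.
\end{lemma}

\begin{proof}
Let $\cX$ be the set of members with $\|\sigma(x)-b\|\leq2R\Delta$, and apply
Lemma~\ref{Labels}. For each part $I$ do the following. Start with one representative of
each restriction to $I$ that occurs in $\cX$. While at least $N$ representatives remain,
use Lemma~\ref{Exchange} to delete one that has an exchange in $I$. Output the remaining
representatives of all parts. Their number is at most $pN\leq nL$.

Let $x$ be a member within distance $R$ of $x^*$. Then $x\in\cX$, and $x$ agrees with
$x^*$ on at least $p-R=\lambda^{33}$ parts. By Lemma~\ref{Few}, $x$ has no exchange in one
of these parts, say $I$. So the representative that agrees with $x$ on $I$ is output. By
Lemma~\ref{Labels}(a), its distance from $x^*$ is at most
$R+2\lambda^{11}(R+\lambda^{33})\leq\lambda^{45}R$.
\end{proof}

\subsection{The algorithm and its generalization}

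\begin{theorem}\label{Choice}
The multiple-choice program {\rm(\ref{choice})} can be solved in time $(r\Delta)^{O(r)}$
times a polynomial in the encoding length of the input.
\end{theorem}

\begin{proof}
We maintain an integer $D$ and a list of at most $nL$ selections, one of which is within
distance $D$ of $x^*$. Initially $D=n$ and the list holds any one selection. Apply
Lemma~\ref{Refine} to every member. This gives at most $nL^2$ selections, one of which is
within distance $R:=\lfloor D/\lambda^{46}\rfloor$ of $x^*$. If $R=0$, return the cheapest
of them with sum $b$, or report infeasibility if there is none. Otherwise apply
Lemma~\ref{Prune} and repeat with $D$ replaced by $\lambda^{45}R\leq D/\lambda$. There are
at most $1+\log_2n$ rounds, each of them efficient, and (\ref{Lbound}) gives the time
bound.
\end{proof}

For flows we also need bricks with binary multiplicities and variables with convex costs.
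These are handled by the standard Graver augmentation scheme \cite{HOW2,KLO}. The Graver
basis of a matrix consists of the nonzero integer kernel vectors that are not a
sign-compatible sum of two such vectors. We use two published facts. By Seb\H{o}
\cite{Seb}, every integer kernel vector of a matrix with $\nu$ columns is a sign-compatible
sum of at most $2\nu$ positive integer multiples of Graver basis elements. By the Steinitz
lemma \cite{GS}, vectors in $\R^r$ of norm at most $1$ that sum to zero can be ordered so
that all partial sums have norm at most $r$.

In the next theorem, $\hat f$ is the largest value of $|f_j|$ on $\{0,\dots,u_j\}$, over
all $j$.

\begin{theorem}\label{General}
There is an algorithm that, given integer matrices $A_1,\dots,A_n,W$ with $r$ rows and
entries of absolute value at most $\Delta$, integer vectors $w^i,b,u$, multiplicities
$m_i\in\Z_+$, and convex functions $f_j:\Z\to\Z$, solves the integer program
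$$\min\Big\{\sum_iw^ix^i+\sum_jf_j(y_j)\ :\ \sum_iA_ix^i+Wy=b\,,\ \ \one x^i=m_i\,,\ \
x\geq0\,,\ \ 0\leq y\leq u\Big\}$$
in time $(r\Delta)^{O(r)}$ times a polynomial in $\log(\hat f+2)$ and the encoding length
of the data.
\end{theorem}

\begin{proof}
Let $\nu$ be the number of variables and $F$ the objective function. A Graver basis
element of the matrix of all the equations is a sign-compatible sum of {\em unit moves}.
A unit move either transfers one unit between two coordinates of some $x^i$ or changes
some $y_j$ by one. It changes the $r$ linking rows by a vector of norm at most $2\Delta$.
In a Steinitz order the proper partial sums of these vectors are distinct, by minimality.
So there are at most $\Gamma:=(4r\Delta+1)^r$ moves.

Given a feasible point $z=(x,y)$ and a positive integer $\alpha$, form the following
multiple-choice program. For each coordinate $a$ of each $x^i$, create
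$\min\{\Gamma,\lfloor x^i_a/\alpha\rfloor\}$ bricks. Such a brick chooses a coordinate $a'$
of $x^i$, possibly $a$ itself. It then contributes column $a'$ minus column $a$ of $A_i$,
at cost $\alpha(w^i_{a'}-w^i_a)$. For each $j$, let $k^-\leq k\leq k^+$ be the range of
integers with $|k|\leq\Gamma$ and $0\leq y_j+\alpha k\leq u_j$. For each $k$ with
$k^-<k\leq k^+$, create a brick that contributes either $0$ at no cost, or the column $W_j$
at cost $f_j(y_j+\alpha k)-f_j(y_j+\alpha(k-1))$. Subtract $k^-W_j$ from the target, which
is initially zero. If a brick offers the same vector twice, keep the cheaper option.

This program has at most $2\Gamma\nu$ bricks, so Theorem~\ref{Choice} solves it within the
claimed time. By convexity, an optimal solution may be assumed to use the bricks of each
$y_j$ in increasing order of $k$. It then describes a feasible point at least as good as
every feasible $z+\alpha g$ with $g$ in the Graver basis. Do this for all powers of two
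$\alpha$ up to the largest $m_i$ or $u_j$, and move to the best point found.

Let $z^*$ be optimal, and write $z^*-z=\sum_k\alpha_kg_k$ as in Seb\H{o}'s theorem. Each
point $z+\alpha_kg_k$ is feasible, and separable convexity gives
$$F(z)-F(z^*)\ \leq\ \sum_k\big(F(z)-F(z+\alpha_kg_k)\big)\ .$$
So one term gains at least a $1/(2\nu)$ fraction of the gap. Rounding its $\alpha_k$ down to
a power of two keeps at least half of that gain. Hence polynomially many moves reach an
optimum.

To find a first feasible point, take any $x\geq0$ with $\one x^i=m_i$, take $y=0$, and add
$2r$ bounded variables whose columns are the positive and negative unit vectors. Minimize
their sum by the same method.
\end{proof}

Omitting $x$ gives the following corollary. It improves the factor $(r\Delta)^{O(r^2)}$ of
\cite{EW} and disproves the ILP Hypothesis \cite{RW}.

\begin{corollary}
A linear or separable convex integer program with $r$ equations, coefficients bounded by
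$\Delta$, and finite bounds on the variables can be solved in time $(r\Delta)^{O(r)}$ times
a polynomial.
\end{corollary}

Taking $W$ to be minus the identity, Theorem~\ref{General} also removes $n$ from the factor
$(nr\Delta)^{O(r)}$ of \cite[Theorem 1.3]{JOS} for combinatorial $n$-fold programs with
integer costs.

\section{Multicommodity flows}\label{Flows}

\subsection{Many-commodity transshipment}

Below, $\hat f$ is the largest absolute value that a cost function of an edge $e$ takes on
$\{0,\dots,u_e\}$, over all edges. The {\em input length} is the encoding length of the
digraph, the numerical data and $\hat f$.

\vskip.2cm\noindent
{\bf Theorem \ref{Convex}.}
{\em There is an algorithm that, given a digraph with $t$ edges, demands $d^1,\dots,d^l$,
capacities $u$, a positive integer $U$, convex functions $f_e$ and arbitrary functions
$g^k_e$, solves problem {\rm(\ref{flow})} with the additional constraints $x^k_e\leq U$ in
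time $(tU)^{O(t)}$ times a polynomial in the input length.}

\begin{proof}
Let the columns of $A_k$ be the flows for $d^k$ with at most $\min\{U,u_e\}$ units on each
edge $e$. There are at most $(U+1)^t$ of them. If some commodity has none, the problem is
infeasible. Let $w^k$ list their commodity costs, and put $m_k:=1$. Let $y_e$ be the total
flow on $e$, with upper bound $u_e$ and cost $f_e$. Take $W$ to be minus the identity and
$b:=0$. Now apply Theorem~\ref{General} with $r=t$ and $\Delta=U$.
\end{proof}

If all costs are nondecreasing on $\Z_+$, then removing directed cycles from the flow of a
commodity preserves feasibility and does not raise the cost. So the additional constraints
do not change the optimal value when $U$ is the largest total supply of a commodity.

\vskip.2cm
With linear commodity costs, a large commodity can be cut into small ones. The next lemma
is a flow version of the faithful decompositions of Cslovjecsek, Kouteck\'y, Lassota,
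Pilipczuk and Polak \cite{CKLPP}. We use Gale's theorem \cite{Gal}: if an integer vector $q$
has entries summing to zero and $x\in\Z_+^t$, then there is a flow $x'\leq x$ for $q$ if and
only if, for every vertex set $X$, the sum $q(X)$ is at most the total of $x$ on the edges
leaving $X$.

\begin{lemma}\label{Pieces}
Let $d$ be a demand vector with entries summing to zero and at most $\tau$ terminals, where
$\tau\geq4$. In time $2^{O(\tau)}$ times a polynomial one can write $d=\sum_jm_jq^j$, with at
most $\tau+1$ terms, $m_j\in\Z_+$, and demand vectors $q^j$ of total supply at most
$\tau^\tau$, so that every flow for $d$ is a sum of a circulation and $m_j$ flows for each
$q^j$. If $d$ has a single source or a single sink and any number of terminals, then such a
decomposition, with fewer than $s$ terms of total supply one, can be found in polynomial time.
\end{lemma}

\begin{proof}
Here a circulation means a flow for the zero vector. The last statement follows from path
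decomposition, with one $q^j$ for each source--sink pair.

For the first statement, assume $d\neq0$. Let $C$ be the cone of real vectors $q$ supported
on the terminals such that, for all sets $X$ of terminals, $q(X)\geq0$ if $d(X)\geq0$ and
$q(X)\leq0$ if $d(X)\leq0$. This cone is pointed and contains $d$, and the entries of each of
its members sum to zero. By Cramer's rule and Hadamard's inequality, its extreme rays are
generated by integer vectors of norm at most $\tau^{\tau/2}$. By Carath\'eodory's theorem and
linear programming, we can write $d=\sum_j\alpha_jq^j$ with at most $\tau$ such generators and
$\alpha_j\geq0$. Put $m_j:=\lfloor\alpha_j\rfloor$. Add the remainder $d-\sum_jm_jq^j$, an
integer vector in $C$, as one more term with multiplicity one. Every term has total supply at
most $\tau^{\tau/2+2}\leq\tau^\tau$.

Let $q,q'\in C$ be integer vectors and let $x$ be a flow for $q+q'$. If $q(X)>0$ for a vertex
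set $X$, then $d(X)>0$ and so $q'(X)\geq0$. Hence $q(X)\leq(q+q')(X)$, which is at most the
total of $x$ on the edges leaving $X$. By Gale's theorem there is a flow $x'\leq x$ for $q$,
and $x-x'$ is a flow for $q'$. Splitting off the terms one at a time proves the lemma.
\end{proof}

\noindent
{\bf Theorem \ref{Linear}.}
{\em There is an algorithm that, given a digraph with $t$ edges, demands $d^1,\dots,d^l$,
capacities $u$, convex functions $f_e$ and linear functions $g^k_e$, solves problem
{\rm(\ref{flow})} in time $(t\tau^\tau)^{O(t)}$ times a polynomial in the input length.}

\begin{proof}
We may assume that the entries of each $d^k$ sum to zero. Decompose each $d^k$ by
Lemma~\ref{Pieces}, noting that $\tau\leq s\leq2t$. For each term $m_jq^j$ of commodity $k$,
create a brick of multiplicity $m_j$. Its columns are the flows for $q^j$ of norm at most
$\tau^\tau$, priced by the linear costs of commodity $k$. If a term with $m_j>0$ has no such
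flow, the problem is infeasible. For each commodity and each of the at most $2^t$ directed
cycles, create a variable between $0$ and $\max_eu_e$. Its column is the incidence vector of
the cycle, and its cost is the corresponding linear cost. Add the variables for the total
flows as in the previous proof.

Every flow for $q^j$ is the sum of directed cycles and an acyclic flow, and the latter has norm
at most the total supply of $q^j$. So by Lemma~\ref{Pieces}, every feasible point of
(\ref{flow}) arises from a solution of this program with the same cost. Conversely, adding up
the parts of each commodity turns a solution of the program into a feasible point of
(\ref{flow}) with the same cost. Apply Theorem~\ref{General} with $r=t$ and $\Delta=\tau^\tau$.
\end{proof}

\subsection{Multicommodity transportation}

Here supplier $i\in[m]$ holds $s^i_k$ units of commodity $k\in[l]$, and consumer $j\in[n]$
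requires $c^j_k$ units of it. One unit of commodity $k$ has volume $v_k\in\Z_+$, and the edge
$(i,j)$ can carry a total volume of $u_{i,j}$. The variable $x^j_{i,k}\in\Z_+$ is the amount of
commodity $k$ sent from $i$ to $j$.

\vskip.2cm\noindent
{\bf Theorem \ref{Transportation}.}
{\em There is an algorithm that, given such data with all $c^j_k\leq U$ and arbitrary functions
$f_{i,j},g^j_{i,k}:\Z\to\Z$, solves the problem
\begin{align*}
\min\quad&\sum_{i,j}\Big(f_{i,j}\Big(\sum_kv_kx^j_{i,k}\Big)+\sum_kg^j_{i,k}(x^j_{i,k})\Big)\\
\mbox{\rm s.t.}\quad&\sum_jx^j_{i,k}=s^i_k\,,\quad\sum_ix^j_{i,k}=c^j_k\,,\quad
\sum_kv_kx^j_{i,k}\leq u_{i,j}\,,\quad x^j_{i,k}\in\Z_+
\end{align*}
in time $(mlU)^{O(ml)}$ times a polynomial in the encoding length of the data and of the cost
values.}

\begin{proof}
Let $S_j\subseteq\{0,\dots,U\}^{ml}$ be the set of vectors $x^j$ that satisfy the demand and
capacity constraints of consumer $j$. If some $S_j$ is empty, the problem is infeasible. The
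objective is a sum of functions of the separate $x^j$, and the remaining constraints say that
$\sum_jx^j$ is the vector of supplies. Apply Theorem~\ref{Choice} with $r=ml$ and $\Delta=U$.
\end{proof}

\section{Discussion}\label{Discussion}

Any improvement of the quadratic exponent for flows had to pass through general integer
programming. Consider a system $Az=b$, $\one z=k$, $z\in\{0,1\}^n$, with $A\in\{0,1\}^{r\times n}$.
Take vertices $v_0,\dots,v_r$. Join $v_{j-1}$ to $v_j$ by two parallel edges of capacities $b_j$
and $k-b_j$, and join $v_0$ to $v_r$ by an edge of capacity $n-k$. Commodity $i$ is one unit sent
from $v_0$ to $v_r$. It pays $1$ on the first edge of pair $j$ if $A_{ji}=0$, pays $1$ on the
second if $A_{ji}=1$, and pays nothing elsewhere. The capacities force exactly $k$ commodities
onto the long route, and transshipments of cost zero correspond to solutions of the system. This
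digraph has $2r+1$ edges.

Hence a factor $2^{o(t\log t)}$ in Theorem~\ref{Convex} or Theorem~\ref{Linear}, even for unit
commodities, would give a factor $2^{o(r\log r)}$ for all $0/1$ programs with $r$ equations. The
known lower bound of this order \cite{KPW} assumes the Exponential Time Hypothesis, which recent
preprints claim to refute (see \cite{MIT}). We therefore make no claim of optimality. The
constants in our exponents are also large.

The main open question is whether problem (\ref{flow}), with convex commodity costs and arbitrary
binary demands, can be solved in time $t^{O(t)}$ times a polynomial. Our algorithm samples whole
bricks and needs each brick to be small. A large commodity with convex costs need not split into
small independent ones. Even with linear costs, the pieces in Lemma~\ref{Pieces} may be exponential
in the number of terminals. For the unrestricted convex problem, $t^{O(t^2)}$ remains the best
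factor that we know.

\end{document}
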